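\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\ee{\mathbb{E}}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Signature Jumps and Alexander Roots for Long Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting distribution of the roots of the Alexander polynomial of a long orbit of a three-dimensional flow. For an ergodic aperiodic measure with helicity $H\ne0$, the degree grows like $|H|T^2$, the roots equidistribute on the unit circle, and asymptotically at least half of them lie exactly on it.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

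The jumps of the Levine-Tristram signature function $\sigma_K$ of a knot are controlled by the roots of its Alexander polynomial $\Delta_K$. The following statement goes back to Milnor and Matumoto. It is the case of knots in a theorem of Gilmer and Livingston~\cite[Theorem 2.1]{GL} that covers all links.
\vskip.05in

\noindent{\bf Theorem.} {\it If $\omega$ and $\omega'$ are the endpoints of a closed arc of the unit circle, then $|\sigma_K(\omega)-\sigma_K(\omega')|$ is at most twice the number of roots of $\Delta_K$ on that arc, counted with multiplicity.}
\vskip.05in

This inequality is silent about the roots off the circle, and it may be far from an equality. For a natural family of large knots, one would like to know how many roots there are, where they lie, and what share of them the signature accounts for. The long orbits of a flow form such a family. Gambaudo and Ghys~\cite{GG1} found the growth of their signatures. Dehornoy~\cite{De2} raised the problem of understanding their Alexander polynomials, and took a first step by confining the roots for Lorenz knots to an annulus.

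The methods that work for signatures do not carry over. A band move changes a signature by at most one, so an orbit may be cut into standard pieces. There is no comparable control on the degree or the roots of the Alexander polynomial. We proceed instead by showing that the coefficients are small. This forces the arguments of the roots to be evenly spread, and so it suffices to find their density at one point. The theorem above, applied near $1$, bounds that density from below, and the bound turns out to be sharp.

\section{Statements of results}\label{sec.results}

Let $X$ be a $C^1$ vector field on $\rr^3$ with flow $\phi_t$. It may have zeros. We only study bounded sets of orbits, so we assume that $X$ vanishes outside a ball $B$. An invariant Borel probability measure $\mu$ on $B$ is {\it aperiodic} if every orbit has measure zero. Its {\it helicity} is
$$H(\mu)=\iint G(a,b)\,d\mu(a)\,d\mu(b),\qquad G(a,b)=\frac{\det(X(a),X(b),a-b)}{4\pi|a-b|^3}.$$
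The integral converges by Lemma~\ref{unit}. For the volume measure of a divergence-free field, it is the usual helicity~\cite{Ar}.

An {\it orbit knot} of length $T$ is a piecewise $C^2$ knot $K=\gamma\cup\beta$, where $\gamma$ is an embedded orbit arc $\phi_{[0,T]}(x)$ and $\beta\subset B$ is a polygonal arc. We also allow $\gamma$ to be a closed orbit of least period $T$, with $\beta$ empty. A sequence of orbit knots $K_n=\gamma_n\cup\beta_n$ of lengths $T_n$ {\it tends to} $\mu$ if the following hold.
\begin{enumerate}
\item[(i)] $T_n\to\infty$, and the normalized time measures $\mu_n$ on $\gamma_n$ converge weakly to $\mu$.
\item[(ii)] The arcs $\beta_n$ have a bounded number of edges. The number of crossings between $\beta_n$ and $\gamma_n$, averaged over all directions of projection, is $O(T_n^{3/2})$.
\end{enumerate}
The second condition is mild. Most arcs with two edges satisfy it, and if $X$ is real analytic near the orbits, then so does any sequence of arcs with boundedly many edges (Lemma~\ref{closing}).

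Write $\Delta_n$ and $\sigma_n$ for the Alexander polynomial and the signature function of $K_n$, with the convention that positive torus knots have negative signature. Normalize $\Delta_n$ to be a polynomial with nonzero constant term, and let $d_n$ be its degree. Let $\nu_n$ be the measure on the Riemann sphere that counts the roots of $\Delta_n$ with multiplicity. Let $\lambda$ be the uniform probability measure on the unit circle.

\begin{thm}\label{main}
Suppose that $K_n$ tends to an ergodic aperiodic measure with helicity $H$. Then
$$\frac{d_n}{T_n^2}\longrightarrow |H|\qquad\text{and}\qquad \frac{\nu_n}{T_n^2}\longrightarrow |H|\,\lambda\quad\text{weakly}.$$
Moreover, $d_n$ differs from twice the genus of $K_n$ by $o(T_n^2)$.
\end{thm}

By Birkhoff's theorem, condition (i) holds along the orbit of almost every point. In particular, Theorem~\ref{main} applies to almost every orbit of an ergodic volume-preserving flow on a compact domain. Ergodicity is needed only to bound the degree from above.

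\begin{thm}\label{roots}
Suppose that $K_n$ tends to an aperiodic measure with helicity $H$. Then $(\nu_n-d_n\lambda)/T_n^2\to0$ weakly, and $\liminf d_n/T_n^2\ge|H|$. For every closed interval $I\subset[0,1]$,
$$\liminf_{n\to\infty}\frac{\nu_n(\{e^{2\pi i\theta}:\theta\in I\})}{T_n^2}\ \ge\ |H|\int_I|1-2\theta|\,d\theta .$$
\end{thm}

Together, these give:

\begin{cor}\label{half}
In the setting of Theorem~\ref{main}, suppose that $H\ne0$, and let $0<s\le1/2$. Among the roots of $\Delta_n$ with argument in $[-2\pi s,2\pi s]$, a proportion of at least $1-s-o(1)$ lie on the unit circle. In particular, at least $(1/2-o(1))\,d_n$ roots lie on the unit circle.
\end{cor}

The roots counted here are those forced by the signature. Thus, near $1$, the theorem of \S\ref{sec.intro} accounts for nearly all the roots. We do not determine the exact proportion of roots on the whole circle.

For a Laurent polynomial $P$, let $\|P\|$ be the maximum of $|P|$ on the unit circle. It bounds every coefficient of $P$. Theorem~\ref{roots} rests on the next result.

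\begin{thm}\label{height}
Suppose that $K_n$ tends to an aperiodic measure with helicity $H$. Then $\log\|\Delta_n\|=o(T_n^2)$, and, uniformly for $\theta\in[0,1]$,
$$\sigma_n(e^{2\pi i\theta})=-2\theta(1-\theta)\,H\,T_n^2+o(T_n^2).$$
\end{thm}

For Lorenz knots, no limiting measure is needed.

\begin{prop}\label{lorenz}
A nontrivial Lorenz knot of genus $g$ satisfies $\|\Delta\|\le(8g+6)^{\sqrt{4g+2}}$. Along every sequence of Lorenz knots with $g\to\infty$, the roots of $\Delta$ equidistribute on the unit circle.
\end{prop}

Estimates for diagrams are proved in \S\ref{sec.layers}, and estimates for orbits in \S\ref{sec.cross}. Theorems~\ref{height}, \ref{roots} and~\ref{main} are then proved, in that order, in \S\ref{sec.height}, \S\ref{sec.roots} and \S\ref{sec.main}. The last section contains examples and the proof of Proposition~\ref{lorenz}.

The study of knot invariants of long orbits began with Arnold~\cite{Ar}. For smooth ergodic volume-preserving flows, the signature formula in Theorem~\ref{height} is due to Gambaudo and Ghys~\cite{GG1} at $\theta=1/2$ and to Baader~\cite{Ba} in general. We borrow their reduction to torus links by band moves. Baader also found the growth of the slice genus. Dehornoy and Rechtman~\cite{DR} found that of the Seifert genus for right-handed flows, and Baader and March\'e~\cite{BM} treated finite type invariants. The use of singular surfaces in \S\ref{sec.main} follows an idea of Freedman and He~\cite{FH}.

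Dehornoy~\cite{De1} asked why the Alexander polynomials of Lorenz knots have small coefficients and how their roots are distributed. His theorem in~\cite{De2} bounds the moduli of all the roots, whereas our results concern all but a negligible share of them and also control their arguments. Equidistribution for torus knots is proved in~\cite{RS}. Dunfield and Tiozzo~\cite{DT} study the roots for random positive $3$--braids, which follow a different pattern.

\section{Diagrams built from layered tangles}\label{sec.layers}

A {\it stratification} of an oriented link diagram $D$ consists of two pieces of data. The first is a family of disjoint discs in the plane, called {\it cells}, whose interiors contain all the crossings and whose boundaries are transverse to $D$. The second is an integer {\it level} for each component of the tangle in each cell. We require that when components of different levels cross, the one of higher level is on top.

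The stratification has {\it type} $(M,r)$ if the cells contain $M\ge1$ arcs in all, and $r$ crossings have both strands at the same level. Self-crossings of a component are counted in $r$. Let $w(D)$ denote the writhe.

\begin{prop}\label{strat}
Suppose that a diagram $D$ of a knot $K$ has a stratification of type $(M,r)$. Then $\|\Delta_K\|\le 3^r(4M)^M$. For all $\theta\in[0,1]$,
$$\big|\sigma_K(e^{2\pi i\theta})+2\theta(1-\theta)\,w(D)\big|\le 2r+CM\log^2(2M),$$
where $C$ is an absolute constant.
\end{prop}

\subsection{The Alexander polynomial}

\begin{lem}\label{bridge}
Suppose that a link diagram is divided into $M$ overpasses and $M$ underpasses, and that each underpass contains at most $\ell$ crossings. Then $\|\Delta\|\le(2\ell+2)^M$.
\end{lem}

\begin{proof}
The over presentation of the link group~\cite[Chapter VI]{CF} has a generator for each overpass. For each underpass it has a relation $x=WyW^{-1}$, where $W$ has length at most $\ell$. On the unit circle, the absolute values of the entries in any row of its Alexander matrix therefore add up to at most $2\ell+2$. Up to a unit, $\Delta$ is a minor of this matrix of size $M-1$.
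\end{proof}

We now prove the first bound in Proposition~\ref{strat}. Within one level of one cell, traverse the arcs in the order of their initial points, and then traverse the closed components. When a crossing within this level is first met as an undercrossing, apply the skein relation $\nabla(D_+)-\nabla(D_-)=z\nabla(D_0)$. Then continue from the same point in both of the new diagrams. This leaves unchanged the part already traversed, and it preserves the condition on levels.

Do this for all levels and all cells. Each of the $r$ crossings is treated at most once along any branch of the process. Since $|z|=|t^{1/2}-t^{-1/2}|\le2$ on the unit circle, we get $\|\Delta_K\|\le3^r\max\|\Delta_{D'}\|$. Here $D'$ ranges over diagrams in which every cell holds a descending tangle, and these still have $M$ arcs in all.

If a cell of $D'$ contains a closed component, or if a component misses all the cells, then the link is split and $\Delta_{D'}=0$. Otherwise, the arcs in each cell can be placed in distinct horizontal planes and moved freely within them. Draw each arc as a radial segment, then a circular arc parallel to the boundary of the cell, then a second radial segment. Put lower arcs closer to the boundary. At every crossing, a circular arc now passes under a radial segment. Lemma~\ref{bridge} applies with $\ell=2M-2$, and the bound follows.

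\subsection{The signature}

The second bound is trivial for $\theta=0,1$. Fix $\theta\in(0,1)$, and for an oriented link diagram put
$$\Phi(D)=\sigma_D(e^{2\pi i\theta})+2\theta(1-\theta)\,w(D).$$
This is additive under split union and vanishes on diagrams without crossings. An oriented band move adds a row and a column to a suitable Seifert matrix, so it changes the signature by at most $1$. Hence a planar band move changes $\Phi$ by at most $1$, and smoothing a crossing changes $\Phi$ by at most $2$.

A {\it closure} $\hat\tau$ of a tangle diagram $\tau$ in a disc is obtained by joining the endpoints by disjoint oriented arcs outside the disc.

\begin{lem}\label{cut}
Suppose that all crossings of $D$ lie in disjoint discs containing tangles $\tau_i$ with $m_i$ arcs. For any choice of closures, $|\Phi(D)|\le\sum_i(|\Phi(\hat\tau_i)|+m_i)$.
\end{lem}

\begin{proof}
Just outside the $i$th disc, perform one band move for each closing arc of $\hat\tau_i$, innermost arcs first. This turns $D$ into the split union of the $\hat\tau_i$ and a diagram without crossings.
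\end{proof}

Call a tangle diagram {\it layered} if it consists of arcs without self-crossings, ordered so that earlier arcs pass over later ones. Two layered diagrams with the same oriented pairing of the endpoints and the same order represent isotopic tangles. They also have the same writhe, since the crossings between two arcs add up to the intersection number of these arcs. They therefore give the same values of $\Phi$.

\begin{lem}\label{layered}
Every closure of a layered tangle with $m\ge1$ arcs has $|\Phi|\le Cm\log^2(2m)$.
\end{lem}

\begin{proof}
First consider a {\it block}, in which $a$ parallel strands cross over $c$ parallel strands. Suppose that two adjacent strands of one family have opposite orientations. Two band moves, one on each side of the block, turn them into a split unknot whose crossings have total sign zero. After at most $a+c$ band moves, we may thus assume that each family is coherently oriented.

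The braid closure of such a block is the torus link $T(a,c)$, with writhe $ac$, or else its mirror image. Up to an error $O(a+c)$, the signature of $T(a,c)$ is a signed count of the points $(i/a,j/c)$ in the unit square. A point counts $-1$ if $\theta<i/a+j/c<\theta+1$, and $+1$ otherwise; see~\cite{Li} and~\cite[\S5]{GG2}. Comparing areas, the signature is $-2\theta(1-\theta)ac+O(a+c)$. By Lemma~\ref{cut}, every closure of every block has $|\Phi|\le C(a+c)$.

Next consider a {\it shuffle}. Its arcs run across a rectangle, and each is either high or low. Arcs of the same kind are disjoint, high arcs pass over low arcs, and on the right side the high arcs come first. Let $S(m)$ be the maximum of $|\Phi|$ over closures of shuffles with at most $m$ arcs. A shuffle may be performed by shuffling each half of the left endpoints, and then exchanging the low arcs of the first half with the high arcs of the second half in a single block. By Lemma~\ref{cut}, $S(m)\le2S(\lceil m/2\rceil)+Cm$. Hence $S(m)\le Cm\log(2m)$.

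Finally, let $\Psi(m)$ be the corresponding maximum for layered tangles. Put all the endpoints on one side of a rectangle. Call the first half of the arcs high and the others low. Redraw the tangle as a shuffle that separates the endpoints of the two kinds, followed by one layered tangle for each kind. Then $\Psi(m)\le2\Psi(\lceil m/2\rceil)+S(2m)+Cm$, which gives the result.
\end{proof}

To finish the proof of Proposition~\ref{strat}, smooth the $r$ crossings within levels. This changes $\Phi$ by at most $2r$. Any closed component in a cell is now a split unknot whose crossings have total sign zero, and we delete it. Every cell then holds a layered tangle, and Lemmas~\ref{cut} and~\ref{layered} apply. \qed

\section{Counting the crossings of an orbit}\label{sec.cross}

From now on, $K_n$ tends to an aperiodic measure $\mu$ with helicity $H$. We usually drop the index $n$, and we take $n$ to be large. The letter $C$ denotes constants that depend only on $X$, on $B$, and on the bounds in condition (ii). Integrals along orbits are taken with respect to time.

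\subsection{Averages over directions}

Let $v$ be a unit vector. A {\it crossing} in direction $v$ is an ordered pair $(a,b)$ of points on the curves under consideration, with $b-a$ a positive multiple of $v$. We say that $b$ is over $a$. Write $\ee$ for the average over $v\in S^2$.

By the area formula for the Gauss map, the average number of crossings in a Borel set $U$ of pairs is $\iint_U|G|$. The average of their signed count is $\iint_UG$. Along $\beta$, the velocity replaces $X$ in the definition of $G$. Lemma~\ref{unit} and condition (ii) show that $\iint_{K\times K}|G|$ is finite. For almost every $v$, the knot $K$ thus has finitely many crossings, all transverse and away from the corners. Triple points, if there are any, can be removed by a small perturbation of the diagram.

The unit tangent vector of an orbit turns with speed at most $\sup\|DX\|$. So $K$ has total curvature at most $CT$. Let $\ex(u)$ be the number of local extrema on $K$ of the height function in direction $u$. By Milnor~\cite{Mi}, its average is the total curvature divided by $\pi$, whence
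\begin{equation}\label{eq.ex}
\ee\,\ex(u)\le CT.
\end{equation}
For almost every $u$, each plane normal to $u$ meets $K$ in at most $\ex(u)$ points. The same statements hold for arcs, with $\ex(u)+1$ in place of $\ex(u)$ in the last one.

Let $w(v)$ be the writhe of the diagram of $K$ in direction $v$. As $v$ moves, $w(v)$ changes only when $\pm v$ crosses the tangent indicatrix, and then by $\pm1$; see~\cite{Fu, Ci}. It follows that $|w(v)-w(v')|\le\ex(v\times v')$ for almost all $v,v'$. Averaging over independent $v$ and $v'$ gives
\begin{equation}\label{eq.wr}
\ee\,|w-\ee w|\le CT.
\end{equation}

\subsection{Degenerate pairs}

\begin{lem}\label{unit}
For every point $b$ and every orbit arc $\alpha$ of duration at most $1$, we have $\int_\alpha|G(a,b)|\,da\le C$.
\end{lem}

\begin{proof}
We may replace $X(b)$ by $X(b)-X(a)$ in the determinant. This gives
$$|G(a,b)|\le C\,\frac{|X(a)\times(a-b)|}{|a-b|^2}.$$
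The integral of this fraction along $\alpha$ is the length of the radial projection of $\alpha$ to the unit sphere about $b$. By Crofton's formula, that length is $\pi$ times the average number of intersections of $\alpha$ with a plane through $b$. It is therefore at most $\pi$ plus the total curvature of $\alpha$.
\end{proof}

Call a pair $(a,b)$ {\it $\eta$--degenerate} if $|\det(X(a),X(b),a-b)|\le\eta$.

\begin{lem}\label{kernel}
\begin{enumerate}
\item[(a)] For every $b$, we have $\int_\gamma|G(a,b)|\,da\le CT$.
\item[(b)] For each $\epsilon>0$ there is an $\eta>0$ with the following property. For all large $n$ and all $b$, the points $a$ with $(a,b)$ $\eta$--degenerate contribute at most $\epsilon T$ to this integral.
\item[(c)] The function $A(b)=\int G(a,b)\,d\mu(a)$ is continuous, and $T^{-1}\int_\gamma G(a,b)\,da\to A(b)$ uniformly in $b$. Also $\ee w=HT^2+o(T^2)$.
\end{enumerate}
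\end{lem}

\begin{proof}
Part (a) is immediate from Lemma~\ref{unit}. For the rest we may assume $b\in B$, since otherwise $G(a,b)=0$.

Let $V(b,\rho)$ be the closed set of points $x$ such that $|\phi_t(x)-b|\le\rho$ for some $|t|\le1$. Put $m(\rho)=\sup_{b\in B}\mu(V(b,\rho))$. As $\rho\to0$, the set $V(b,\rho)$ decreases to an orbit arc, which has measure zero. Since $B$ is compact, it follows that $m(\rho)\to0$. Covering $B$ by finitely many balls of radius $\rho$ and using weak convergence, we get
$$\limsup_{n\to\infty}\ \sup_{b\in B}\mu_n(V(b,\rho))\le m(2\rho).$$

Cut $\gamma$ into arcs of duration $1$, with one shorter arc at the end. Any of these arcs that comes within $\rho$ of $b$ lies in $V(b,\rho)$. By Lemma~\ref{unit},
$$\frac1T\int_{\{a\in\gamma\,:\,|a-b|\le\rho\}}|G(a,b)|\,da\le C\,m(2\rho)+o(1),$$
uniformly in $b$. A degenerate pair with $|a-b|>\rho$ has $|G|\le\eta/\rho^3$. Choosing first $\rho$ and then $\eta$ proves (b).

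By the invariance of $\mu$ and Lemma~\ref{unit}, we also have $\int_{|a-b|\le\rho}|G(a,b)|\,d\mu(a)\le Cm(\rho)$. Hence, up to uniformly small errors, $G$ may be replaced by a continuous function in the integrals against both $\mu$ and $\mu_n$. This proves the first sentence of (c). It also shows that $T^{-2}\iint_{\gamma\times\gamma}G\to\int A\,d\mu=H$. By condition (ii), the crossings that involve $\beta$ contribute only $O(T^{3/2})$ to $\ee w$.
\end{proof}

\subsection{Closing arcs}

\begin{lem}\label{closing}
Join the ends of an embedded orbit arc $\gamma$ of duration $T\ge1$ to a point $q\in B$ by straight segments. For $q$ outside a set of volume $O(T^{-1/2})$, the average number of crossings between these segments and $\gamma$ is at most $T^{3/2}$. If $X$ is real analytic near a compact invariant set, then orbit arcs in that set have on average $O(T)$ crossings with every segment.
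\end{lem}

\begin{proof}
Consider a segment with direction $u$. Each of its crossings with $\gamma$ in direction $v$ gives a point of $\gamma$ on a plane normal to $u\times v$. For $q$ uniform in $B$, the direction $u$ has bounded density on the sphere, and hence so does the direction of $u\times v$. By the bound~\eqref{eq.ex} for $\gamma$, the average number of crossings over $q$ and $v$ is $O(T)$. Markov's inequality gives the first claim.

In the analytic case, the functions $t\mapsto\langle\phi_t(x),u\rangle-c$ on $[0,1]$ form an analytic family with parameters in a compact set. The number of isolated zeros in such a family is uniformly bounded~\cite{Gb}.
\end{proof}

\section{Proof of Theorem~\ref{height}}\label{sec.height}

The levels in our stratification come from pieces of invariant surfaces.

\begin{lem}\label{levels}
For each $\eta>0$ there is a $\delta>0$ with the following property. Let $v$ be a unit vector, and let $Q\subset v^\perp$ be a square of side $\delta$. Then there is an integer-valued function on the column $Q+\rr v$ that is constant along orbit arcs in the column and is nondecreasing in the direction $v$. Moreover, any two points that differ by a multiple of $v$ and have the same value form an $\eta$--degenerate pair.
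\end{lem}

\begin{proof}
Regard $v$ as vertical. Let $X'$ be the horizontal part of $X$, and let $q$ be the center of $Q$. Fix a small $\zeta>0$, and call a height $z$ {\it regular} if $|X'(q+zv)|\ge\zeta$.

At a regular height, take a short horizontal segment through $q+zv$ perpendicular to $X'$, and flow it for a short time in both directions. By the inverse function theorem, the resulting surface is a graph over a disc about $q$. By compactness, the radius of this disc is bounded below in terms of $\zeta$ and $X$ alone. So if $\delta\le\zeta/2$ is small enough, the surface contains a graph $S_z$ over $Q$ whose heights are within $\zeta/3$ of $z$. An orbit arc in the column that meets $S_z$ is contained in $S_z$.

Choose a maximal set of regular heights at mutual distances at least $\zeta$. The corresponding surfaces are disjoint and cut the column into slabs. Number the slabs from below, including each surface in the slab above it. This defines the function.

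Let $a$ and $b$ be points of $B$ that lie in one slab and on one vertical line. Then
$$|\det(X(a),X(b),a-b)|\le|X'(a)|\,|X'(b)|\,|a-b|.$$
If the slab lies between two chosen heights that differ by less than $2\zeta$, then $|a-b|\le3\zeta$. Otherwise, maximality shows that $a$ is within $2\zeta$ of a point $q+zv$ with $z$ not regular, and so $|X'(a)|\le C\zeta$. In both cases the determinant is at most $C\zeta$, which is at most $\eta$ for small $\zeta$. Pairs with a point outside $B$ have determinant zero.
\end{proof}

Fix $\epsilon>0$. Take $\eta$ from Lemma~\ref{kernel}(b) and $\delta$ from Lemma~\ref{levels}. Choose a random orthonormal frame $(u_1,u_2,v)$, and let $D$ be the diagram of $K$ in direction $v$.

In the plane $v^\perp$, draw a square grid of mesh $\delta$ with axes $u_1,u_2$, covering the projection of $B$. Add the projection of $\beta$, and add a line parallel to $u_2$ through each vertex of $\beta$. These lines and segments cut the squares into convex regions. For almost every frame and almost every position of the grid, they are transverse to the projection of $\gamma$ and avoid its self-crossings.

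Take as cells slightly shrunken copies of the convex regions, with levels given by Lemma~\ref{levels}. Put each crossing that involves $\beta$ in a small cell of its own, with its two arcs at different levels. This is a stratification of $D$; let $(M,r)$ be its type.

Every crossing counted by $r$ is an $\eta$--degenerate crossing of $\gamma$. Therefore $\ee r\le\epsilon T^2$. There are at most $C/\delta$ lines, and each meets $D$ in at most $\ex(u_1)+\ex(u_2)$ points. By~\eqref{eq.ex} and condition (ii),
$$\ee M\le CT/\delta+CT^{3/2}.$$
Apply Markov's inequality to $r$, to $M$, and to~\eqref{eq.wr}. Using Lemma~\ref{kernel}(c), we find for each large $n$ a frame with
$$r\le4\epsilon T^2,\qquad M\le CT^{3/2},\qquad w(D)=HT^2+o(T^2).$$
Proposition~\ref{strat} now gives
$$\log\|\Delta_K\|\le C\epsilon T^2+o(T^2),\qquad \big|\sigma_K(e^{2\pi i\theta})+2\theta(1-\theta)HT^2\big|\le C\epsilon T^2+o(T^2).$$
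Since $\epsilon$ was arbitrary, the theorem follows. \qed

\section{Proof of Theorem~\ref{roots}}\label{sec.roots}

Let $P$ be an integer polynomial of degree $d$ with $P(0)\ne0$. We use the theorem of Erd\H{o}s and Tur\'an~\cite{ET}, in the form given by Ganelius~\cite{Ga}. It states that the number of roots of $P$ with argument in an interval of length $2\pi s$ differs from $sd$ by at most $16\sqrt{d\log\|P\|}$.

The degree $d_n$ is at most the crossing number of $K_n$, which is $O(T^2)$ by Lemma~\ref{kernel}(a) and condition (ii). By Theorem~\ref{height}, each sector of angle $2\pi s$ therefore contains $sd_n+o(T^2)$ roots of $\Delta_n$.

By Jensen's formula, the sum of $\log|\alpha|$ over the roots $\alpha$ outside the unit circle is at most $\log\|\Delta_n\|$. The roots are symmetric under $\alpha\mapsto1/\alpha$. So, for each $\epsilon>0$, only $o(T^2)$ of them have $\big|\log|\alpha|\big|>\epsilon$. Together with the count in sectors, this shows that $(\nu_n-d_n\lambda)/T^2\to0$.

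Now let $I=[\theta_1,\theta_2]$ be contained in $[0,1/2]$ or in $[1/2,1]$. By the theorem of \S\ref{sec.intro} and Theorem~\ref{height}, the number of roots on the corresponding arc is at least
$$\tfrac12\big|\sigma_n(e^{2\pi i\theta_2})-\sigma_n(e^{2\pi i\theta_1})\big|=|H|T^2\int_I|1-2\theta|\,d\theta+o(T^2).$$
A general interval is handled by splitting it at $1/2$, as $\Delta_n(-1)\ne0$.

Finally, take $I=[0,s]$ with $s\le1/2$. The roots on this arc lie in a sector of angle $2\pi s$, so
$$sd_n\ge s(1-s)|H|T^2-o(T^2).$$
Dividing by $s$ and then letting $s\to0$ gives $\liminf d_n/T^2\ge|H|$. \qed

\section{Proof of Theorem~\ref{main}}\label{sec.main}

Assume now that $\mu$ is ergodic, and let $g$ be the genus of $K$. We have $d_n\le2g$. In view of Theorem~\ref{roots}, it is enough to prove that
\begin{equation}\label{eq.upper}
2g\le|H|T^2+o(T^2).
\end{equation}

\subsection{Singular spanning surfaces}\label{subsec.sing}

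Suppose that $K$ bounds a singular connected oriented surface of genus $h$ in $S^3$. Suppose also that the surface is embedded on a collar of its boundary, and that its interior meets $K$ transversally in $p$ points. Removing a thin neighborhood of $K$ leaves a properly mapped surface of Euler characteristic $1-2h-p$. It represents the generator of the second relative homology group of the knot exterior. Gabai~\cite[Corollary 6.18]{Gi} proved that singular surfaces and embedded surfaces define the same Thurston norm. Therefore
\begin{equation}\label{eq.gabai}
2g\le2h+p.
\end{equation}

We start from the singular disc $F(a,s)=a+sv$, where $a\in K$ and $0\le s\le\infty$, and where $s=\infty$ is sent to the point at infinity. Its interior meets $K$ once for each crossing in direction $v$. We will cancel most of the intersections of opposite signs in bundles, using one handle for each pair of bundles.

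\subsection{Tubes}\label{subsec.tubes}

A {\it tube} of length $L$ is a $C^1$ embedding $D^2\times[0,L]\to\rr^3$ of the form $(y,t)\mapsto\phi_t(\iota(y))$, where $D^2$ is the closed unit disc. It has {\it width} at most $\delta$ if every cross-section $D^2\times\{t\}$ has image of diameter at most $\delta$. The next lemma is a version of Rokhlin's lemma.

\begin{lem}\label{rokhlin}
Let $L>3$ and $\delta>0$. There are finitely many disjoint tubes $Z_j$ of length $L$ and width at most $\delta$, and a number $\rho_0<1$, with the following property. The union $U$ of their open subsets $\{|y|<\rho_0,\ 1<t<L-1\}$ has $\mu(U)>1-3/L$.
\end{lem}

\begin{proof}
Almost every orbit is dense in the support of $\mu$, so the support contains a point that is neither fixed nor periodic. Let $R$ be large. Choose a small closed round disc $\Sigma$ centered at that point and transverse to $X$, to which no orbit returns in time at most $R$. For all but countably many radii, the orbits through $\partial\Sigma$ form a null set; choose such a radius.

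Let $\Sigma_0$ be the open set of interior points whose first return to $\Sigma$ exists and is an interior point. The return time $\tau$ is continuous on $\Sigma_0$. By ergodicity, the map $(y,t)\mapsto\phi_t(y)$ sends $\{y\in\Sigma_0,\ 0\le t<\tau(y)\}$ injectively onto a set of full measure. By invariance, $\mu$ corresponds to a product $\xi\times dt$. Since $\tau\ge R$, we have $\xi(\Sigma_0)\le1/R$.

Apply the Vitali covering theorem for Radon measures. It gives finitely many disjoint closed round discs in $\Sigma_0$, with $\xi$--null boundaries, that carry all but $1/R$ of the measure $\tau\,d\xi$. We take them so small that on each one $\tau$ varies by less than $1$, and so that each stays of diameter at most $\delta$ until it returns.

Cut the column over each disc into tubes of length $L$, separated by tiny gaps. This can be done leaving a total time of at most $L+3$ uncovered on each flow line. The tubes then have measure at least $1-(L+4)/R$, and the parts with $1<t<L-1$ carry a fraction $1-2/L$ of it. Take $R$ large and $\rho_0$ close to $1$.
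\end{proof}

Fix $\epsilon>0$, and take $\eta$ from Lemma~\ref{kernel}(b). By the mean ergodic theorem, there is a time $\ell\ge1$ such that the continuous function $\bar A(y)=\ell^{-1}\int_0^\ell A(\phi_t(y))\,dt$ satisfies
$$\int|\bar A|\,d\mu\le|H|+\epsilon.$$
Let $L>\max(3,\ell/\epsilon)$. Let $\delta$ be so small that $\bar A$ varies by at most $\epsilon$ over distances $\delta$, and small enough for Lemma~\ref{disc} below. Choose tubes as in Lemma~\ref{rokhlin}. Below, $C'$ denotes constants that may depend on these choices, but not on $n$ or $v$.

For each $n$ we make two further choices. First, we shrink each $Z_j$ to a radius in $(\rho_0,1)$ for which its side wall misses $\gamma$ and meets $\beta$ transversally in at most $C'$ points. This is possible by the coarea formula and Sard's theorem, since $\beta$ has bounded length and $\gamma$ meets only finitely many flow lines of $Z_j$.

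Second, we choose a flow line $c_j$ of $Z_j$ with $|y|<\rho_0$ that misses $K$ and satisfies $\iint_{\beta\times c_j}|G|\le C'$. This is possible by averaging over $y$, since $|G(a,b)|\le C|a-b|^{-2}$ is locally integrable on $\rr^3$.

Let $n_j$ be the number of flow lines of $Z_j$ that meet $\gamma$. All but at most two of these flow lines, over all $j$, are contained in $\gamma$. Hence
\begin{equation}\label{eq.passes}
\sum_jn_j\le T/L+2.
\end{equation}

\subsection{Cancelling intersections}\label{subsec.cancel}

Let $a\in K$ and $b=a+sv$ with $s>0$. Call the pair $(a,b)$ {\it good} if three conditions hold: $a$ lies on $\gamma$, at time at least $1$ from its ends; $b$ lies in $U$; and the pair is not $\eta$--degenerate.

\begin{lem}\label{disc}
If $\delta$ is small enough in terms of $\eta$ and $X$, then the following holds for every good pair $(a,b)$ with $b\in Z_j$. The component of $F^{-1}(Z_j)$ containing $(a,s)$ is a disc. Its image is a graph $t=f(y)$, which crosses each flow line of $Z_j$ once, transversally, and always with the same sign.
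\end{lem}

\begin{proof}
Consider the map
$$\Theta(t_1,s_1,t_2)=\phi_{t_2}\big(\phi_{t_1}(a)+(s+s_1)v\big).$$
Its Jacobian at the origin is $\det(X(a),v,X(b))$. This has absolute value at least $\eta/C$, and also $s\ge\eta/C$. By the inverse function theorem and compactness, there are $\rho<\min(1,s)/2$ and $\delta$, depending only on $\eta$ and $X$, with two properties. The map $\Theta$ is a diffeomorphism on $[-\rho,\rho]^3$, and the image of the open cube contains the closed $\delta$--ball about $b$.

The cross-section of $Z_j$ through $b$ lies in this ball. So each of its points is $\Theta(t_1,s_1,t_2)$ for a unique triple in the cube. Flowing back for time $t_2$ keeps us inside $Z_j$, since $b\in U$, and brings us to the image of $F$. The parameters $(t_1,s_1)$ so obtained fill a closed disc, whose image is a graph as claimed. The uniqueness of the triple shows that this disc is open in $F^{-1}(Z_j)$. The sign is that of the Jacobian of $\Theta$.
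\end{proof}

Let $\mathcal E_j$ be the set of components of $F^{-1}(Z_j)$ that contain a good pair. Let $e_j$ be their number, and let $w_j$ be the sum of their signs. Match them in pairs of opposite signs, leaving $|w_j|$ unmatched.

For each matched pair, remove the interiors of the two discs. Join their boundary circles by the singular annulus in the side wall of $Z_j$ that interpolates linearly between the two graphs. The surface stays oriented, and its genus rises by one. The new annulus misses $\gamma$ and meets $\beta$ in at most $C'$ points.

Each unmatched disc meets $\gamma$ in at most $n_j$ points. Let $N$ be the number of crossings of $K$ that involve $\beta$ or are not good. Then~\eqref{eq.gabai} gives, for almost every $v$,
\begin{equation}\label{eq.count}
2g\le N+\sum_jn_j|w_j|+C'\sum_je_j .
\end{equation}

\subsection{The count}\label{subsec.count}

We average~\eqref{eq.count} over $v$. Since $U$ is open, $\gamma$ spends a time at most $3T/L$ outside $U$ when $n$ is large. By Lemma~\ref{kernel}(a), (b) and condition (ii),
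$$\ee N\le C\epsilon T^2+o(T^2).$$
Each disc in $\mathcal E_j$ gives one crossing of $c_j$ over $K$, so $\ee e_j\le C'T$. The last term of~\eqref{eq.count} therefore has average $O(T)$.

Let $I_j(v)$ be the signed number of crossings of $c_j$ over $K$. Every good one among them comes from a disc in $\mathcal E_j$. Hence $|w_j-I_j|$ is at most the number of crossings of $c_j$ over $K$ that are not good. The degenerate ones contribute at most $\epsilon LT$ to the average. Those within time $1$ of the ends of $c_j$ contribute at most $CT$. Those over $\beta$, or near the ends of $\gamma$, contribute at most $C'$. Thus
$$\ee\,|w_j-I_j|\le(\epsilon L+C)T+C'.$$

The number $I_j(v)$ is the intersection number of $K$ with the strip $c_j-[0,\infty)v$. As $v$ moves along a great circle to $v'$, the two infinite edges of this strip sweep out sectors in two planes normal to $v\times v'$. So $|I_j(v)-I_j(v')|\le2\ex(v\times v')$. By~\eqref{eq.ex}, it follows that $\ee\,|I_j-\ee I_j|\le CT$. By Lemma~\ref{kernel}(c) and the choice of $c_j$, we have $\ee I_j=T\int_{c_j}A+o(T)$. Combining these estimates with~\eqref{eq.passes} and $1/L\le\epsilon$, we get
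$$\ee\sum_jn_j|w_j|\le T\sum_jn_j\Big|\int_{c_j}A\,\Big|+C\epsilon T^2+o(T^2).$$

The function $A$ is bounded by $C$, so the integrals of $A$ and $\bar A$ along $c_j$ differ by at most $C\ell\le C\epsilon L$. The integrals of $|\bar A|$ along any two flow lines of $Z_j$ differ by at most $\epsilon L$. The flow lines counted by the $n_j$ are disjoint, and all but two of them lie in $\gamma$. Consequently,
$$\sum_jn_j\Big|\int_{c_j}A\,\Big|\le\int_\gamma|\bar A|+C\epsilon T+C'\le(|H|+C\epsilon)T+o(T).$$

We conclude that $2g\le(|H|+C\epsilon)T^2+o(T^2)$. As $\epsilon$ was arbitrary, this proves~\eqref{eq.upper} and Theorem~\ref{main}. \qed

For Corollary~\ref{half}, note that the sector in question contains $2s|H|T^2+o(T^2)$ roots by Theorem~\ref{main}. By Theorem~\ref{roots}, at least $2s(1-s)|H|T^2-o(T^2)$ of them lie on the unit circle.

\section{Some examples}\label{sec.ex}

\subsection{Torus knots}

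Let $X$ be linear on each member of a family of nested standard tori, with positive frequencies whose ratio varies. Consider a torus on which the frequencies $\alpha_1,\alpha_2$ have irrational ratio. Its invariant measure is a limit of closed orbits $T(p_n,q_n)$ on nearby tori, with $p_n/T_n\to\alpha_1$ and $q_n/T_n\to\alpha_2$. Here $d_n=(p_n-1)(q_n-1)$ and $H=\alpha_1\alpha_2$, in agreement with Theorem~\ref{main}. All the roots lie on the unit circle, so the proportion in Corollary~\ref{half} can exceed $1/2$. We do not know whether the proportion $1/2$ occurs for some flow.

A large writhe does not by itself give equidistribution. The connected sum of $n$ positive trefoils has a diagram of writhe $3n$, yet its Alexander polynomial has only two distinct roots.

\subsection{Lorenz knots}

We prove Proposition~\ref{lorenz}. A Lorenz knot is the closure of a positive permutation braid on $p+q$ strands, of the following form~\cite{BW}. For $i\le p$, the $i$th strand moves to position $i+k_i$, where $k_1\le\dots\le k_p=q$, and it has only overcrossings. The other $q$ strands have only undercrossings.

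After destabilizing, we may assume that $p\ge2$, $k_1\ge2$ and $k_{p-1}=k_p$; see~\cite{BK}. The number of crossings $c=\sum k_i$ is then at least $2(p-2)+2q$. The knot is fibered, with $\deg\Delta=2g=c-p-q+1$. It follows that $c\le4g+2$.

Let $b$ be the number of strands that start in the first $p$ positions and end in the last $q$. The same number move the other way. Each strand of the first group crosses each strand of the second, so $b^2\le c$. The closed braid is divided into $b$ overpasses and $b$ underpasses. By Lemma~\ref{bridge},
$$\|\Delta\|\le(2c+2)^b\le(8g+6)^{\sqrt{4g+2}}.$$
Thus $\log\|\Delta\|=o(g)$. Equidistribution follows as in \S\ref{sec.roots}, with an error $O(g^{3/4}\sqrt{\log(2g)})$ for the number of roots in any sector. \qed

The braid itself forms a single cell of type $(p+q,0)$. If $(p+q)\log^2(p+q)=o(g)$, then Proposition~\ref{strat} gives $\sigma(-1)=-g+o(g)$. So at least $g-o(g)$ of the $2g$ roots lie on the unit circle.

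\subsection{Flows on the three-sphere}

Let $X$ be a smooth vector field on $S^3$, with an ergodic aperiodic measure $\mu$. For a point $o\in S^3$, let $r$ be a smooth positive function on $S^3\setminus\{o\}$ that equals the distance to $o$ near $o$. By Fubini's theorem, we can choose $o$ so that $c=\int r^{-1}\,d\mu$ is finite.

Replace $o$ by its sphere of tangent directions. The result is a closed ball, which we place in $\rr^3$, preserving orientation. In polar coordinates one sees that $rX$ extends smoothly to this ball and is tangent to its boundary. The field $rX$ preserves the ergodic probability measure $\mu'=\mu/(cr)$. On almost every orbit, a time $T$ for $X$ corresponds to a time $(c+o(1))T$ for $rX$. All the theorems of \S\ref{sec.results} therefore hold for $\mu$--almost every orbit of $X$, with closing arcs chosen in this model and with $H=c^2H(\mu')$.

\begin{thebibliography}{99}

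\bibitem{Ar} V. I. Arnold, {\it The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. {\bf 5} (1986), 327--345.

\bibitem{Ba} S. Baader, {\it Asymptotic concordance invariants for ergodic vector fields}, Comment. Math. Helv. {\bf 86} (2011), 1--12.

\bibitem{BM} S. Baader and J. March\'e, {\it Asymptotic Vassiliev invariants for vector fields}, Bull. Soc. Math. France {\bf 140} (2012), 569--582.

\bibitem{BK} J. Birman and I. Kofman, {\it A new twist on Lorenz links}, J. Topol. {\bf 2} (2009), 227--248.

\bibitem{BW} J. Birman and R. Williams, {\it Knotted periodic orbits in dynamical systems I: Lorenz's equations}, Topology {\bf 22} (1983), 47--82.

\bibitem{Ci} D. Cimasoni, {\it Computing the writhe of a knot}, J. Knot Theory Ramifications {\bf 10} (2001), 387--395.

\bibitem{CF} R. Crowell and R. Fox, {\it Introduction to knot theory}, Ginn, Boston, 1963.

\bibitem{De1} P. Dehornoy, {\it Les n{\oe}uds de Lorenz}, Enseign. Math. {\bf 57} (2011); arXiv:0904.2437.

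\bibitem{De2} P. Dehornoy, {\it On the zeroes of the Alexander polynomial of a Lorenz knot}, Ann. Inst. Fourier {\bf 65} (2015), 509--548.

\bibitem{DR} P. Dehornoy and A. Rechtman, {\it Vector fields and genus in dimension 3}, Int. Math. Res. Not. (2022); arXiv:1910.03450.

\bibitem{DT} N. Dunfield and G. Tiozzo, {\it Roots of Alexander polynomials of random positive 3-braids}, preprint, 2024.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, {\it On the distribution of roots of polynomials}, Ann. of Math. {\bf 51} (1950), 105--119.

\bibitem{FH} M. Freedman and Z.-X. He, {\it Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. {\bf 134} (1991), 189--229.

\bibitem{Fu} F. B. Fuller, {\it The writhing number of a space curve}, Proc. Nat. Acad. Sci. U.S.A. {\bf 68} (1971), 815--819.

\bibitem{Gi} D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. {\bf 18} (1983), 445--503.

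\bibitem{Gb} A. Gabrielov, {\it Projections of semi-analytic sets}, Funct. Anal. Appl. {\bf 2} (1968), 282--291.

\bibitem{GG1} J.-M. Gambaudo and \'E. Ghys, {\it Signature asymptotique d'un champ de vecteurs en dimension 3}, Duke Math. J. {\bf 106} (2001), 41--79.

\bibitem{GG2} J.-M. Gambaudo and \'E. Ghys, {\it Braids and signatures}, Bull. Soc. Math. France {\bf 133} (2005), 541--579.

\bibitem{Ga} T. Ganelius, {\it Sequences of analytic functions and their zeros}, Ark. Mat. {\bf 3} (1954), 1--50.

\bibitem{GL} P. Gilmer and C. Livingston, {\it Signature jumps and Alexander polynomials for links}, Proc. Amer. Math. Soc. {\bf 144} (2016), 5407--5417.

\bibitem{Li} R. Litherland, {\it Signatures of iterated torus knots}, Lecture Notes in Math. {\bf 722}, Springer, 1979, 71--84.

\bibitem{Mi} J. Milnor, {\it On the total curvature of knots}, Ann. of Math. {\bf 52} (1950), 248--257.

\bibitem{RS} A. Ray and T. Shah, {\it Arithmetic invariants of torus links}, arXiv:2511.03446.

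\end{thebibliography}

\end{document}
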